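\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\imu}{\mathrm{i}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Almost sure global existence under the null condition]{On almost sure global existence for quasilinear wave equations with null condition and non-localized data}
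\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasilinear wave equation, null condition, random initial data, almost sure scattering}

\begin{abstract}
We consider quasilinear wave systems on $\R^3$ which satisfy the null condition. For an arbitrary datum in the unweighted space $H^{N+1}(\R^3)\times H^N(\R^3)$, $N$ large, we prove that almost surely all small multiples of its physical-space randomization lead to global solutions which decay like $t^{-1}$ and scatter. The theorem of Klainerman and Christodoulou thus holds almost surely without any localization of the data. The proof rests on a probabilistic dispersive estimate without logarithmic loss and on a non-concentration property on backward light cones, which we propagate along the nonlinear flow. No commuting vector fields other than translations are used.
\end{abstract}

\maketitle

\section{Introduction and main result}

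This article is concerned with the quasilinear wave system
\begin{equation}\label{eq:QW}
\begin{aligned}
\Box u&=h^{\alpha\beta}(u,\partial u)\,\partial_\alpha\partial_\beta u+b(u,\partial u)\qquad\text{on }\R\times\R^3,\\
(u(0),\partial_tu(0))&=f=(f_0,f_1)
\end{aligned}
\end{equation}
for $u$ with values in $\R^m$. Here $\Box=\partial_t^2-\Delta$, $\partial=(\partial_0,\dots,\partial_3)$ with $\partial_0=\partial_t$, and repeated indices are summed. We write $|u|_k=\sum_{|\gamma|\le k}|\partial^\gamma u|$. The functions $b$ and $h^{\alpha\beta}=h^{\beta\alpha}$ are smooth, the $h^{\alpha\beta}$ are symmetric matrices, and
\begin{equation}\label{eq:Taylor}
h^{\alpha\beta}=g^{\alpha\beta\nu}(\partial_\nu u)+O(|u|_1^2),\qquad b=q^{\alpha\beta}(\partial_\alpha u,\partial_\beta u)+O(|u|_1^3)
\end{equation}
with linear maps $g^{\alpha\beta\nu}$ and bilinear maps $q^{\alpha\beta}$. We impose the \emph{null condition}
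\begin{equation}\label{eq:Null}
g^{\alpha\beta\nu}\xi_\alpha\xi_\beta\xi_\nu=0,\qquad q^{\alpha\beta}\xi_\alpha\xi_\beta=0\qquad\text{whenever }\xi_0^2=\xi_1^2+\xi_2^2+\xi_3^2.
\end{equation}

Klainerman~\cite{Kl86} and Christodoulou~\cite{Ch86} proved that small, smooth and localized data for such systems lead to global solutions. Without~\eqref{eq:Null} this is false~\cite{Jo81}. The local theory of~\eqref{eq:QW} takes place in the translation invariant space
\[
\cH=H^{N+1}(\R^3)\times H^N(\R^3),
\]
whereas the global theory requires the data to be concentrated around some point. Our goal is to remove this requirement. We show that the global theory holds for almost every small datum in $\cH$, in the sense of a randomization in physical space.

Much work has been devoted to weakening the localization. Pusateri and Shatah~\cite{PS13} use the weights $|x|$ and $|x|^2$. Hidano and Yokoyama~\cite{HY19} lowered the weights needed in the vector field method, and Zhang and Zhou~\cite{ZZ26} rely on spatial decay and angular regularity. For irrotational Chaplygin gases, Gao and Yin~\cite{GY26} reached the weight $\la x\ra^{1+\mu}$ with $\mu>0$. Anderson and Pasqualotto~\cite{AP19} allow data localized around finitely many points which may be far apart. If the nonlinearity is cubic, Gao, Li and Yin~\cite{GLY26} obtain global solutions with the weight $\la x\ra^\mu$ and almost global solutions for small data in $\cH$. They point out that global existence in $\cH$ is unknown even in that case. For data in $L^1$-based spaces, the classical argument of Klainerman and Ponce~\cite{KP83} reaches quadratic nonlinearities only in dimensions $d\ge6$.

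\subsection{Randomization}

The study of dispersive equations with random data goes back to Bourgain~\cite{Bo96} and to Burq and Tzvetkov~\cite{BT08}. It has mainly been used to lower the regularity of the data, see for instance~\cite{DLM20,Br20} for energy-critical wave equations and~\cite{Br21b} for a wave equation with derivative nonlinearity. Murphy~\cite{Mu19} observed that a randomization in physical space can serve as a substitute for spatial decay, and applied it to a final-state problem for the Schr\"odinger equation, see also~\cite{NY19}. Bringmann~\cite{Br21} and Spitz~\cite{Sp22} combined it with other randomizations to prove almost sure scattering for the cubic wave equation on $\R^4$. All of these equations are semilinear.

\subsection{Definition of the randomization}

Take $\ph\in C_c^\infty((-1,1)^3)$ which equals $1$ near the origin and whose translates $\ph_i=\ph(\cdot-i)$, $i\in\Z^3$, sum to $1$. Let $(X_i)_{i\in\Z^3}$ be independent real random variables on a probability space $(\Omega,\mathbb P)$ such that $\mathbb E\,e^{\lambda X_i}\le e^{c\lambda^2}$ for some $c>0$ and all $i$ and $\lambda\in\R$. Random signs and standard Gaussians are examples. Following~\cite{Mu19}, the \emph{randomization} of $f\in\cH$ is the locally finite sum
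\begin{equation}\label{eq:Rand}
f^\om=\sum_{i\in\Z^3}X_i(\om)\,\ph_if.
\end{equation}

\begin{rem}\label{rem:Bumps}
This procedure does not localize the data. Let $\psi$ be a smooth pair supported in the set where $\ph=1$, let $(a_i)\in\ell^2(\Z^3)$, and put $f=\sum_ia_i\psi(\cdot-i)$. For random signs we get $f^\om=\sum_i\pm a_i\psi(\cdot-i)$, so that $|f^\om|=|f|$. For suitable $(a_i)$, no $f^\om$ belongs to $L^p$ for any $p<2$, or to $\la x\ra^{-\mu}L^2$ for any $\mu>0$.
\end{rem}

\subsection{Main result}

Our result reads as follows.

\begin{thm}\label{thm:Main}
Let $N\ge1500$ be an integer and assume~\eqref{eq:Taylor} and~\eqref{eq:Null}. There are $\eps_0,C>0$ with the following property. For every $f\in\cH$ there is a random variable $\Lambda\ge0$ with
\begin{equation}\label{eq:Moments}
\|\Lambda\|_{L^p_\om}\le C\sqrt p\,\|f\|_{\cH}\qquad\text{for all }p\in[1,\infty)
\end{equation}
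such that, whenever $\eps>0$ and $\eps\Lambda(\om)\le\eps_0$, the system~\eqref{eq:QW} with data $\eps f^\om$ has a unique global solution $(u,\partial_tu)\in C(\R,\cH)$. It satisfies
\[
\la t\ra\,\big\||u(t)|_2\big\|_{L^\infty}+\la t\ra^{-\frac1{200}}\|(u,\partial_tu)(t)\|_{\cH}\le C\eps\Lambda(\om)
\]
for all $t\in\R$. Moreover, $u$ scatters: there are solutions $u_\pm$ of $\Box u_\pm=0$ with
\[
\|(u,\partial_tu)(t)-(u_\pm,\partial_tu_\pm)(t)\|_{H^1\times L^2}\le C(\eps\Lambda(\om))^2\la t\ra^{-\frac1{10}}\qquad\text{for }\pm t\ge0.
\]
\end{thm}

In particular, for almost every $\om$ all sufficiently small multiples of $f^\om$ give global solutions. For fixed $\eps$, the bound~\eqref{eq:Moments} shows that the exceptional set has probability at most $C\exp(-c\,\eps^{-2}\|f\|_\cH^{-2})$. In the setting of Remark~\ref{rem:Bumps}, the theorem allows infinitely many bumps at arbitrary lattice points, and only the $\ell^2$-norm of their amplitudes has to be small. We are not aware of an earlier global result for the class~\eqref{eq:QW}--\eqref{eq:Null} with data of this generality.

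\begin{rem}
The randomization cannot be dropped from Theorem~\ref{thm:Main}. The equation $\Box u=u^3$ belongs to our class, and it has a solution with data $(0,\psi)$, $\psi\in C_c^\infty$, which blows up. The rescaled data $(0,\lambda^{-2}\psi(\cdot/\lambda))$ also lead to blow-up and tend to zero in $\cH$ as $\lambda\to\infty$. We make no claim about \emph{all} small data in $\cH$ for particular subclasses of~\eqref{eq:QW}. We have not tried to optimize $N$.
\end{rem}

The starting point of the proof is the idea of Spitz~\cite{Sp22}. A randomization in physical space gives the free wave $F$ the dispersive decay of localized data. In dimension four this yields $F\in L^1_tL^\infty_x$, which is exactly what a Gronwall argument for the energy needs. The energy estimate for~\eqref{eq:QW} likewise involves $\int_0^t\||u|_2\|_{L^\infty}\dd s$, but two new obstacles appear.

First, the best possible decay in dimension three is $t^{-1}$. At this rate the integral grows like $\log t$ and the energy like a small power of $t$, which is acceptable. With any loss, even a power of $\log t$, Gronwall's inequality no longer gives a polynomial bound. The estimates in~\cite[Section~3]{Sp22} only reach rates below $t^{-1}$. We obtain the exact rate in Proposition~\ref{prop:ProbDecay} by writing $tF(t,x)$ as an average of random sums indexed by a Vapnik--Chervonenkis class, to which Dudley's entropy bound applies.

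Second, the decay is now needed for $u$ itself and not only for $F$. To propagate it, we consider the integral of $|u|^2$ over the part of a backward light cone where $t\sim S$. The energy bounds this integral by about $S$, a value which is attained by a wave focusing at the vertex. For randomized data the integral is much smaller, uniformly over all cones (Proposition~\ref{prop:ProbCone}), and we show that the nonlinear solution retains the bound $S^{2/5}$. On the other hand, an angular decomposition around the vertex shows that null forms gain a factor $S^{-1/2}$ when they are integrated over a cone (Lemma~\ref{lem:Cone}). As $\frac25<\frac12$, Kirchhoff's formula then returns the decay $t^{-1}$.

Several ingredients are adaptations of known ideas. Kirchhoff's formula was combined with $L^2$-bounds on cones by Eardley and Moncrief~\cite{EM82}, and fluxes through cones enter the random data theory in~\cite{Br20,Br21}. The use of positivity and spherical means is due to John~\cite{Jo79}. Lemmas~\ref{lem:Cone} and~\ref{lem:Plane} are normal form arguments in the spirit of~\cite{Sh85,PS13}. The Sobolev embedding in the direction variable used in Lemma~\ref{lem:Plane} is a familiar device for rough symbols, cf.~\cite{RT04,St10}.

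Section~\ref{sec:Prelim} contains the notation and the deterministic estimates, including the two lemmas on null forms. Section~\ref{sec:Prob} treats free waves with randomized data. In Section~\ref{sec:Global} we carry out the bootstrap argument and deduce Theorem~\ref{thm:Main}.

\section{Notation and preliminaries}\label{sec:Prelim}

We fix $N\ge1500$ and $\delta=\frac1{200}$. Implicit constants may depend on $N$, the nonlinearity, $\ph$, and the constant $c$ in the assumption on the $X_i$. By time reversal we work with $t\ge0$.

\subsection*{Multipliers and propagators}
We denote by $P_\mu$, $\mu\in2^\Z$, the Littlewood--Paley projections on $\R^3$, by $P_{\le\lambda}$ a smooth cutoff to frequencies $|\xi|\lesssim\lambda$, and $P_{>\lambda}=1-P_{\le\lambda}$. We put
\[
K(t)g(x)=\frac{\sin(t|\nabla|)}{|\nabla|}g(x)=\frac1{4\pi t}\int_{|y-x|=t}g\dd\sigma,
\]
as well as $Wf(t)=K'(t)f_0+K(t)f_1$ and $\Box^{-1}H(t)=\int_0^tK(t-s)H(s)\dd s$. Differentiating the formula for $K(t)$ gives
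\begin{equation}\label{eq:Positive}
|Wf(t)|\lesssim K(t)\big(|f_0|+|\nabla f_0|+|f_1|\big)\qquad\text{for }t\ge1.
\end{equation}
A \emph{null form} $Q$ is one of the expressions
\begin{align*}
Q_0(v,w)&=\partial_tv\,\partial_tw-\nabla v\cdot\nabla w=\tfrac12\big(\Box(vw)-v\Box w-w\Box v\big),\\
Q_{\alpha\beta}(v,w)&=\partial_\alpha v\,\partial_\beta w-\partial_\beta v\,\partial_\alpha w=\partial_\alpha(v\partial_\beta w)-\partial_\beta(v\partial_\alpha w).
\end{align*}

\subsection*{Function spaces}
The letters $S,S',R$ denote elements of $2^{\N_0}$. Let $I_1=[0,2]$ and $I_S=[S/2,2S]$ for $S\ge2$. We fix a smooth non-negative partition of unity $(\chi_S)$ on $[0,\infty)$ with $\chi_S$ supported in $I_S$ and $|\chi_S'|\lesssim S^{-1}$. For a vertex $z=(t_0,x_0)$ we define the \emph{cone piece}
\[
\Sigma=\Sigma(z,S,R)=\{(s,x)\colon|x-x_0|=t_0-s,\ s\in I_S,\ t_0-s\in I_R\},\qquad\rho=\min\{S,R\},
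\]
with the measure $\dd\sigma\dd s$. On $\Sigma$ we write $r=t_0-s$ and $x=x_0+r\theta$ with $\theta\in\Sp$. The time $s$ ranges over an interval of length at most $2\rho$, and $\max\{S,R\}\sim\la t_0\ra$ if $\Sigma\ne\emptyset$.

Integration along rays shows that every sphere satisfies
\begin{equation}\label{eq:Trace1}
\int_{|x-x_0|=r}|g|\dd\sigma\le\|\nabla g\|_{L^1}\qquad\text{for }g\in W^{1,1}(\R^3).
\end{equation}
Applying this to $|P_\mu g|^2$, we obtain
\begin{equation}\label{eq:Trace2}
\|g\|_{L^2(\Sigma)}\lesssim\rho^{\frac12}\sup_{s}\sum_{\mu\in2^\Z}\mu^{\frac12}\|P_\mu g(s)\|_{L^2}\lesssim\rho^{\frac12}\sup_{s}\|g(s)\|_{H^1},
\end{equation}
where $s$ runs over the times which occur in $\Sigma$. For $T\in[0,\infty]$ we set
\[
\|g\|_{Z_T}=\sup_{0\le t\le T}\la t\ra\|g(t)\|_{L^\infty}+\sup_\Sigma\rho^{-\frac34}S^{\frac{11}{20}}\|g\|_{L^2(\Sigma)},
\]
the second supremum being taken over all cone pieces with $t_0\le T$. The data will be measured in the norm
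\[
\|f\|_\cD=\|f\|_\cH+\|f_1\|_{\dot H^{-1}}+\big\||Wf|_2\big\|_{Z_\infty}.
\]
Both norms are invariant under spatial translations.

\subsection*{Deterministic estimates}
We begin with the amount of a forward wave that a cone piece can capture.

\begin{lem}\label{lem:Means}
Let $\Sigma=\Sigma(z,S,R)$ with $S\ge4$, let $0\le s'\le S/4$, and let $g\ge0$. Then
\[
\int_\Sigma K(s-s')g\lesssim\rho^2S^{-1}\|g\|_{L^1}.
\]
\end{lem}

\begin{proof}
Put $\tau=s-s'\in[S/4,2S]$. D'Alembert's formula for spherical means gives
\[
\int_{|x-x_0|=r}K(\tau)g\dd\sigma=\frac r2\int_{|r-\tau|\le|y-x_0|\le r+\tau}\frac{g(y)}{|y-x_0|}\dd y.
\]
It therefore suffices to show, for every $D>0$, that
\[
\int\frac rD\,\mathbf 1_{\{|r-\tau|\le D\}}\dd s\lesssim\rho^2S^{-1},
\]
where $s$ runs over the times in $\Sigma$. If $R\le S/16$ or $R\ge8S$, then $|r-\tau|\gtrsim\max\{R,S\}$, and the integral is $O(R\rho/\max\{R,S\})=O(\rho^2/S)$. Otherwise $R\sim S$. Since $r-\tau=t_0+s'-2s$, the integrand is then supported in an interval of length $D$, and the integral is $O(R)$.
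\end{proof}

The next lemma is a dispersive estimate which respects cancellation in the data. Let $\cE$ be the class of all sets $B\cap\{y\colon y_j>a\}$, where $B\subset\R^3$ is a ball, $j\in\{1,2,3\}$ and $a\in\R$. It contains all balls and the empty set. We put
\[
[g]=\sup_{E\in\cE}\Big|\int_Eg\dd y\Big|.
\]

\begin{lem}\label{lem:Disp}
For $t\ge1$ we have
\[
\|K(t)g\|_{L^\infty}+\|K'(t)g\|_{L^\infty}\lesssim t^{-1}\big([g]+[\nabla g]+[\Delta g]\big).
\]
\end{lem}

\begin{proof}
Let $B$ be the ball with center $x$ and radius $t$. By the divergence theorem,
\begin{align*}
K(t)g(x)&=\frac1{4\pi t}\int_B\Big(\frac3tg+\frac{y-x}t\cdot\nabla g\Big)\dd y,\\
K'(t)g(x)&=\frac1tK(t)g(x)+\frac1{4\pi t}\int_B\Delta g\dd y.
\end{align*}
It remains to note that $(y_j-x_j)/t=-1+\int_{-1}^1\mathbf 1_{\{y_j>x_j+at\}}\dd a$ on $B$.
\end{proof}

\begin{cor}\label{cor:L1}
We have $\|Wf\|_{Z_\infty}\lesssim\|f_0\|_{W^{4,1}}+\|f_1\|_{W^{4,1}}$.
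\end{cor}

\begin{proof}
Normalize the right-hand side to $1$. Times $t\le4$ and cone pieces with $S\le2$ are covered by the embedding $W^{4,1}\subset H^2$ and~\eqref{eq:Trace2}. For $t\ge1$ the decay follows from Lemma~\ref{lem:Disp}, since $[g]\le\|g\|_{L^1}$. For $S\ge4$ this decay, \eqref{eq:Positive} and Lemma~\ref{lem:Means} give
\[
\|Wf\|_{L^2(\Sigma)}^2\le\|Wf\|_{L^\infty(\Sigma)}\|Wf\|_{L^1(\Sigma)}\lesssim\rho^2S^{-2}\le\rho^{\frac32}S^{-\frac32}.\qedhere
\]
\end{proof}

We now come to the main deterministic estimate. It splits a null form according to the angular frequency around the vertex of the cone. Low angular frequencies are small because of the null structure. For high angular frequencies the equation turns the integrand into a derivative along the generators of the cone.

\begin{lem}\label{lem:Cone}
Let $\Sigma=\Sigma(z,S,R)$ with $S,R\ge2$. Let $\kappa\in C^1(\R)$ vanish unless $s\in I_S$ and $t_0-s\in I_R$, and let $|\kappa|+\rho|\kappa'|\lesssim1$. Then every null form satisfies
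\[
\Big|\int_\Sigma\kappa(s)\,Q(v,w)\Big|\lesssim\rho^{-\frac12}\|v\|_\Sigma\|w\|_\Sigma
\]
for real $v,w\in C^4$, where $\|v\|_\Sigma=\||v|_1\|_{L^2(\Sigma)}+\rho\|\Box v\|_{L^2(\Sigma)}$.
\end{lem}

\begin{proof}
Call a function \emph{negligible} if its integral against $\kappa$ over $\Sigma$ obeys the asserted bound. In polar coordinates $(r,\theta)$ around $x_0$ let $L=\partial_s-\partial_r$ and $\Lb=\partial_s+\partial_r$. Then
\begin{equation}\label{eq:Polar}
L\Lb v=r^{-2}\Delta_\theta v+\tilde\Box v,\qquad\text{where }\tilde\Box v=\Box v+2r^{-1}\partial_rv,
\end{equation}
and $\|\tilde\Box v\|_{L^2(\Sigma)}\lesssim\rho^{-1}\|v\|_\Sigma$ because $r\sim R\ge\rho$. We call $Y=a(\theta)L+r^{-1}V$ \emph{tangential} if $a$ is a fixed smooth function and $V$ a fixed smooth vector field on $\Sp$. The field $L$ is the derivative along the generators of $\Sigma$. Integrating by parts in $s$ and in $\theta$, we thus get
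\begin{equation}\label{eq:Tangential}
\Big|\int_\Sigma\kappa\,Yg\Big|\lesssim\rho^{-1}\|g\|_{L^1(\Sigma)}.
\end{equation}

We have $\Box(vw)=L\Lb(vw)-2r^{-1}\partial_r(vw)-r^{-2}\Delta_\theta(vw)$, and the last term has mean zero on spheres. Hence $\Box(vw)$ is negligible, and so is $Q_0(v,w)$.

To treat $Q_{\alpha\beta}$, write $\partial_\alpha=c_\alpha\Lb+Y_\alpha$ with $c=\frac12(1,\theta)$ and tangential $Y_\alpha$. Then
\begin{equation}\label{eq:Frame}
Q_{\alpha\beta}(v,w)=\Lb\big(v\,(c_\alpha Y_\beta-c_\beta Y_\alpha)w\big)+Y_\alpha(v\partial_\beta w)-Y_\beta(v\partial_\alpha w).
\end{equation}
The last two terms are negligible by~\eqref{eq:Tangential}. So is $r^{-2}vVw$, since $|Vw|\lesssim r|\nabla w|$. We are left with $a\Lb(vLw)$ and $r^{-1}\Lb(vVw)$. By~\eqref{eq:Polar},
\[
\Lb(vLw)=L(w\Lb v)+v\tilde\Box w-w\tilde\Box v+r^{-2}(v\Delta_\theta w-w\Delta_\theta v).
\]
After multiplication by $a$ the first three terms are negligible. In the last one we integrate by parts on $\Sp$, which produces $r^{-2}\nabla_\theta a\cdot(w\nabla_\theta v-v\nabla_\theta w)$. This is negligible as well.

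It remains to consider $r^{-1}\Lb(vVw)$. Put $\ell=R\rho^{-1/2}\ge1$ and $M=V(\ell^2-\Delta_\theta)^{-1}$. As operators on $L^2(\Sp)$,
\[
\|M\|\lesssim\ell^{-1},\qquad\|[\Delta_\theta,M]\|=\|[\Delta_\theta,V](\ell^2-\Delta_\theta)^{-1}\|\lesssim1,
\]
where the second bound holds by elliptic regularity, as $[\Delta_\theta,V]$ has order two. Let $\la\cdot,\cdot\ra$ be the scalar product of $L^2(\Sp)$. From $V=\ell^2M-M\Delta_\theta$ we obtain
\begin{align*}
\int_{\Sp}\Lb(vVw)\dd\theta&=\ell^2\big(\la\Lb v,Mw\ra+\la v,M\Lb w\ra\big)+\la v,[\Delta_\theta,M]\Lb w\ra\\
&\quad-\big(\la\Lb v,M\Delta_\theta w\ra+\la\Delta_\theta v,M\Lb w\ra\big).
\end{align*}
This has to be integrated against $\kappa r^{-1}r^2\dd s$. The first line contributes at most $CR^{-1}\ell\|v\|_\Sigma\|w\|_\Sigma$, and $R^{-1}\ell=\rho^{-1/2}$. By~\eqref{eq:Polar}, the bracket in the second line equals
\[
r^2\big(L\la\Lb v,M\Lb w\ra-\la\Lb v,M\tilde\Box w\ra-\la\tilde\Box v,M\Lb w\ra\big).
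\]
In the first term we integrate by parts in $s$, using $|(\kappa r^3)'|\lesssim\rho^{-1}Rr^2$. Each of the three terms then contributes at most $C\rho^{-1}R\|M\|\,\|v\|_\Sigma\|w\|_\Sigma$. Since $\rho^{-1}R\|M\|\lesssim\rho^{-1/2}$, the proof is complete.
\end{proof}

The same computation on null hyperplanes yields an $L^2$-estimate. For a compact interval $I\subset I_S$ we define
\[
J_\pm[g](\xi)=\int_I\chi_S(s)e^{\mp\imu s|\xi|}\hat g(s,\xi)\dd s,
\]
where $\hat g$ is the spatial Fourier transform, and
\begin{align*}
\|v\|_{I,\infty}&=\sup_{s\in I}\big(\||v|_1\|_{L^\infty}+S\|\Box v\|_{L^\infty}\big),\\
\|w\|_{I,2}&=\sup_{s\in I}\big(\|w\|_{H^1}+\|\partial w\|_{H^1}+S\|\Box w\|_{H^1}\big).
\end{align*}

\begin{lem}\label{lem:Plane}
For every null form, all $v,w\in C^3(I,H^6)$, $\mu>0$ and $\xi\in\R^3$ we have
\begin{align}
\|J_\pm[Q(v,w)]\|_{L^2(|\xi|\le\mu)}&\lesssim(1+\mu S)^{\frac12+\delta}\|v\|_{I,\infty}\|w\|_{I,2},\label{eq:Plane1}\\
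|J_\pm[Q(v,w)](\xi)|&\lesssim(1+|\xi|S)\|v\|_{I,2}\|w\|_{I,2}.\label{eq:Plane2}
\end{align}
\end{lem}

\begin{proof}
Fix the sign and write $J=J_\pm$. An integration by parts gives
\[
|J[\partial_\alpha g](\xi)|\lesssim(1+|\xi|S)\sup_I\|g\|_{L^1}.
\]
We apply this to the divergences $Q_{\alpha\beta}(v,w)$ and $\Box(vw)$, and we estimate $v\Box w$ and $w\Box v$ directly in $L^1_{t,x}$. This proves~\eqref{eq:Plane2}.

For~\eqref{eq:Plane1} we normalize $\|v\|_{I,\infty}=\|w\|_{I,2}=1$. Given a parameter $\theta\in\Sp$, let
\[
L=\partial_s\mp\theta\cdot\nabla,\qquad\Lb=\partial_s\pm\theta\cdot\nabla,\qquad\nabla_\perp=\nabla-\theta(\theta\cdot\nabla),
\]
so that $L\Lb=\Box+\Delta_\perp$. If a function $g=g_\theta$ depends on $\theta$, then $J[g](\xi)$ means $J[g_\theta](\xi)$ evaluated at $\theta=\xi/|\xi|$, and we set
\[
\|g\|_*=\sup_{s\in I}\|\hat g_{\xi/|\xi|}(s,\xi)\|_{L^2_\xi}.
\]
Bounded factors which depend only on $\theta$ are harmless in these expressions. At $\theta=\xi/|\xi|$ we have $e^{\mp\imu s|\xi|}\widehat{Lg_\theta}=\partial_s(e^{\mp\imu s|\xi|}\hat g_\theta)$, and $\Lb=L\pm2\theta\cdot\nabla$. With all norms on the left taken in $L^2(|\xi|\le\mu)$, it follows that
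\begin{equation}\label{eq:Rules}
\begin{aligned}
J[\nabla_\perp g]&=0,&\|J[g]\|&\lesssim S\|g\|_*,\\
\|J[Lg]\|&\lesssim\|g\|_*,\qquad&\|J[\Lb g]\|&\lesssim(1+\mu S)\|g\|_*.
\end{aligned}
\end{equation}
Writing $\Box(vw)=L\Lb(vw)-\Delta_\perp(vw)$, we see that $\|J[Q_0(v,w)]\|\lesssim1$.

For $Q_{\alpha\beta}$ we use~\eqref{eq:Frame}, now with $c=\frac12(1,\pm\theta)$ and with $Y_\alpha$ a combination of $L$ and $\nabla_\perp$. By~\eqref{eq:Rules} the last two terms in~\eqref{eq:Frame} contribute $O(1)$. The same is true for
\[
\Lb(vLw)=L(w\Lb v)+v\Box w-w\Box v+\nabla_\perp\cdot(v\nabla_\perp w-w\nabla_\perp v).
\]
It remains to treat $\Lb(v\partial_{\perp,j}w)$, where $\partial_{\perp,j}$ is a component of $\nabla_\perp$. Put $\nu=(1+\mu S)^{-1/2}$ and $M=M_\theta=\partial_{\perp,j}(\nu^2-\Delta_\perp)^{-1}$. We claim that
\begin{equation}\label{eq:Mult}
\|g_1Mg_2\|_*\lesssim\nu^{-1-\delta}\sup_{s\in I}\|g_1\|_{L^\infty}\|g_2\|_{H^1}
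\end{equation}
for $g_1,g_2$ independent of $\theta$. The symbol of $M$ is $\imu\nu^{-1}n(\eta_\perp/\nu)$, where $\eta_\perp=\eta-(\eta\cdot\theta)\theta$ and $n(y)=y_j/(1+|y|^2)$. Fix $\eta$ and let $\lambda=|\eta|/\nu$. For $k=1,2$ we have
\[
|\nabla_\theta^k\,n(\eta_\perp/\nu)|\lesssim\la\lambda\ra^k\la\eta_\perp/\nu\ra^{-2},\qquad\int_{\Sp}\la\eta_\perp/\nu\ra^{-4}\dd\theta\lesssim\la\lambda\ra^{-2}.
\]
As a function of $\theta$, $n(\eta_\perp/\nu)$ is therefore $O(1)$ in $H^1(\Sp)$ and $O(\la\lambda\ra)$ in $H^2(\Sp)$. By interpolation it is $O(\nu^{-\delta}\la\eta\ra^\delta)$ in $H^{1+\delta}(\Sp)$. The embedding $H^{1+\delta}(\Sp)\subset C(\Sp)$ and Plancherel's theorem now give
\begin{align*}
\Big\|\sup_\theta\big|\widehat{g_1M_\theta g_2}\big|\Big\|_{L^2_\xi}&\lesssim\|g_1M_\theta g_2\|_{L^2_xH^{1+\delta}_\theta}\le\|g_1\|_{L^\infty}\|M_\theta g_2\|_{L^2_xH^{1+\delta}_\theta}\\
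&\lesssim\nu^{-1-\delta}\|g_1\|_{L^\infty}\|g_2\|_{H^\delta},
\end{align*}
which proves~\eqref{eq:Mult}.

Finally, we use $\partial_{\perp,j}=\nu^2M-\Delta_\perp M$. Modulo terms of the form $\nabla_\perp\cdot g$, we obtain
\begin{align*}
\Lb(v\partial_{\perp,j}w)&=\nu^2\Lb(vMw)-\Lb v\,M\Delta_\perp w-\Delta_\perp v\,M\Lb w\\
&=\nu^2\Lb(vMw)-L(\Lb v\,M\Lb w)+\Lb v\,M\Box w+\Box v\,M\Lb w.
\end{align*}
By~\eqref{eq:Rules}, \eqref{eq:Mult} and $\nu^2(1+\mu S)=1$, each of the four terms contributes $O(\nu^{-1-\delta})$. This implies~\eqref{eq:Plane1}.
\end{proof}

\section{Probabilistic estimates}\label{sec:Prob}

The aim of this section is to show that $\|f^\om\|_\cD$ is almost surely finite. We use the Khintchine inequality~\cite[Lemma~3.1]{BT08},
\begin{equation}\label{eq:Khintchine}
\Big\|\sum_iX_ic_i\Big\|_{L^p_\om}\lesssim\sqrt p\,\|c\|_{\ell^2}.
\end{equation}
It suffices to prove all moment bounds for $p\ge8$. We write $a_i=\|\ph_if\|_\cH$, so that $\sum_ia_i^2\lesssim\|f\|_\cH^2$. The support of $\ph_i$ lies in the cube $C_i=i+[-1,1]^3$, and so
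\[
\|\ph_if_1\|_{\dot H^{-1}}\lesssim\|\ph_if_1\|_{L^{6/5}}\lesssim a_i.
\]
Minkowski's inequality and~\eqref{eq:Khintchine} hence yield
\begin{equation}\label{eq:ProbSob}
\|f^\om\|_{L^p_\om\cH}+\|f_1^\om\|_{L^p_\om\dot H^{-1}}\lesssim\sqrt p\,\|f\|_\cH.
\end{equation}
By Sobolev's embedding and~\eqref{eq:Trace2}, this controls the part of $\||Wf^\om|_2\|_{Z_\infty}$ which comes from times $t\le4$ and from cone pieces with $S\le2$.

The usual way of estimating a supremum, through large Lebesgue exponents, would lose a power of $t$. We avoid this with two standard facts from the theory of empirical processes.
\begin{enumerate}
\item The class $\cE$ has finite Vapnik--Chervonenkis dimension, since this property holds for balls and half-spaces and is preserved under intersections. Consequently there is $C>0$ such that, for every probability measure $\pi$ and every $\eta\in(0,1]$, the set $\{\mathbf 1_E\colon E\in\cE\}$ can be covered by $(C/\eta)^C$ balls of radius $\eta$ in $L^2(\pi)$. See~\cite[Theorem~2.6.4 and Lemma~2.6.17]{VW96}.
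\item (Dudley's bound, \cite[Corollary~2.2.5]{VW96}.) Let $(\Gamma_e)$ be a countable family of random variables with $\|\Gamma_e-\Gamma_{e'}\|_{L^p_\om}\lesssim\sqrt p\,d(e,e')$ for all $p\ge1$, where $d\le1$ is a semimetric with covering numbers $n(\eta)$. Then
\[
\Big\|\sup_{e,e'}|\Gamma_e-\Gamma_{e'}|\Big\|_{L^p_\om}\lesssim\sqrt p\int_0^1\sqrt{\log(1+n(\eta))}\dd\eta.
\]
\end{enumerate}

\begin{lem}\label{lem:Chaining}
Let $g_i\in L^2(\R^3)$ be supported in $C_i$. Then
\[
\Big\|\Big[\sum_iX_ig_i\Big]\Big\|_{L^p_\om}\lesssim\sqrt p\,\Big(\sum_i\|g_i\|_{L^2}^2\Big)^{\frac12}.
\]
\end{lem}

\begin{proof}
Fix $y\in C_0$ and $c\in\ell^2$ with $\|c\|_{\ell^2}=1$, and put $\Gamma_E=\sum_iX_ic_i\mathbf 1_E(i+y)$. This variable only depends on the finite set $E\cap(\Z^3+y)$, so that the family is countable. By~\eqref{eq:Khintchine}, its increments satisfy the hypothesis of~(2) for the metric of $L^2(\pi)$ with $\pi=\sum_ic_i^2\delta_{i+y}$. Since $\Gamma_\emptyset=0$, facts (1) and (2) show that
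\[
\Big\|\sup_{E\in\cE}|\Gamma_E|\Big\|_{L^p_\om}\lesssim\sqrt p,
\]
uniformly in $y$ and $c$. Now
\[
\int_E\sum_iX_ig_i\dd y=\int_{C_0}\sum_iX_i\,g_i(i+y)\mathbf 1_E(i+y)\dd y.
\]
By Minkowski's inequality the left-hand side of the assertion is thus bounded by $C\sqrt p\int_{C_0}(\sum_i|g_i(i+y)|^2)^{1/2}\dd y$. We conclude with the Cauchy--Schwarz inequality.
\end{proof}

This gives the dispersive estimate with the optimal rate.

\begin{prop}\label{prop:ProbDecay}
For all $f\in\cH$ and $p\in[1,\infty)$ we have
\[
\Big\|\sup_{t\ge1}\,t\,\big\||Wf^\om(t)|_2\big\|_{L^\infty}\Big\|_{L^p_\om}\lesssim\sqrt p\,\|f\|_\cH.
\]
\end{prop}

\begin{proof}
For $|\gamma|\le2$, the function $\partial^\gamma Wf^\om$ is a free wave whose data are spatial derivatives of $f_0^\om$ and $f_1^\om$ of order at most three. We apply Lemma~\ref{lem:Disp} and then Lemma~\ref{lem:Chaining}, with $g_i$ a derivative of $\ph_if$ of order at most five.
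\end{proof}

We next show that randomized waves do not concentrate on any backward cone. Here we can afford a small power of $S$.

\begin{prop}\label{prop:ProbCone}
For all $f\in\cH$ and $p\in[1,\infty)$ we have
\[
\Big\|\sup_\Sigma\rho^{-\frac34}S^{\frac{11}{20}}\big\||Wf^\om|_2\big\|_{L^2(\Sigma)}\Big\|_{L^p_\om}\lesssim\sqrt p\,\|f\|_\cH,
\]
where the supremum is taken over all cone pieces with $S\ge4$.
\end{prop}

\begin{proof}
Let $\|f\|_\cH=1$ and $F=Wf^\om$. We define positive functions $m$ and $\varsigma$ by
\[
m(y)=\sum_ia_i^2\la y-i\ra^{-4},\qquad\varsigma(t,\cdot)^2=t^{-1}K(t)m.
\]
Since $|\nabla m|\lesssim m$ and $\|m\|_{L^1}\lesssim1$, Lemma~\ref{lem:Means} and the formula for $K(t)$ show that
\begin{equation}\label{eq:Sigma}
|\nabla\varsigma|\lesssim\varsigma,\qquad\|\varsigma(t)\|_{L^2}\lesssim1,\qquad\int_\Sigma\varsigma^2\lesssim\rho^2S^{-2}.
\end{equation}
For $t\ge1$, estimate~\eqref{eq:Positive} and Sobolev's embedding give $|W(\ph_if)|_3\lesssim a_iK(t)\mathbf 1_{C_i}$. Moreover, $K(t)\mathbf 1_{C_i}\lesssim t^{-1}$. It follows that $\sum_i|W(\ph_if)|_3^2\lesssim\varsigma^2$, and~\eqref{eq:Khintchine} yields
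\[
\big\||F|_3(t,x)\big\|_{L^p_\om}\lesssim\sqrt p\,\varsigma(t,x).
\]
We introduce the random variables
\[
\Lambda_S=\Big(\int_{I_S}\int_{\R^3}|F|_3^8\,\varsigma^{-6}\dd x\dd t\Big)^{\frac18}.
\]
By Minkowski's inequality and~\eqref{eq:Sigma}, $\|\Lambda_S\|_{L^p_\om}\lesssim\sqrt p\,S^{1/8}$ for $p\ge8$. Let $g=\partial^\gamma F$ with $|\gamma|\le2$. Applying~\eqref{eq:Trace1} to $|g|^8\varsigma^{-6}$, we find $\int_\Sigma|g|^8\varsigma^{-6}\lesssim\Lambda_S^8$ for all cone pieces with parameter $S$ simultaneously. H\"older's inequality and~\eqref{eq:Sigma} then give
\[
\int_\Sigma|g|^2\le\Big(\int_\Sigma|g|^8\varsigma^{-6}\Big)^{\frac14}\Big(\int_\Sigma\varsigma^2\Big)^{\frac34}\lesssim\Lambda_S^2\,\rho^{\frac32}S^{-\frac32}.
\]
The supremum in the assertion is therefore bounded by $C\sum_SS^{-1/5}\Lambda_S$. As $\frac18<\frac15$, the claim follows.
\end{proof}

Combining~\eqref{eq:ProbSob} with the two propositions, we arrive at the result of this section.

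\begin{cor}\label{cor:Prob}
We have $\|f^\om\|_{L^p_\om\cD}\lesssim\sqrt p\,\|f\|_\cH$ for all $f\in\cH$ and $p\in[1,\infty)$.
\end{cor}

\section{Almost sure global existence and scattering}\label{sec:Global}

We now prove that data which are small in $\cD$ give global solutions. This part of the argument is deterministic. We first recall the classical local theory, see~\cite{HKM77} and~\cite[Section~6.4]{Ho97}. The estimate in it is the usual energy inequality for the spatial derivatives of $u$, combined with Moser's product and commutator estimates.

\begin{lem}\label{lem:Local}
There is $\eps_1>0$ such that for all sufficiently small $f\in\cH$ the system~\eqref{eq:QW} has a unique local solution $(u,\partial_tu)\in C([0,T],\cH)$. It can be continued as long as $\||u|_2\|_{L^\infty}\le\eps_1$ and $(u,\partial_tu)$ remains bounded in $\cH$. On such an interval,
\begin{equation}\label{eq:Energy}
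\|\partial u(t)\|_{H^N}\lesssim\|f\|_\cH+\int_0^t\big\||u|_2\big\|_{L^\infty}\|(u,\partial_tu)\|_\cH\dd s.
\end{equation}
\end{lem}

By the equation, this solution belongs to $C^k([0,T],H^{N+1-k})$ for $k\le N$. We denote the right-hand side of~\eqref{eq:QW} by $G$. The following consequence of the null condition is well known~\cite{Kl86}.

\begin{lem}\label{lem:Structure}
Let $u$ solve~\eqref{eq:QW} with $|u|_7\le1$. Then $|\partial^\gamma G|\lesssim|u|_7^2$ for $|\gamma|\le5$. For $|\gamma|\le3$, each component of $\partial^\gamma G$ is the sum of a term $O(|u|_7^3)$ and a linear combination of null forms $Q(v,w)$, where $v$ and $w$ are derivatives of components of $u$ of order at most four.
\end{lem}

\begin{proof}
The first assertion is clear. We argue componentwise for the second. A quadratic or cubic form which vanishes on the null cone is divisible by $\xi_0^2-\xi_1^2-\xi_2^2-\xi_3^2$. The quadratic part of $b$ is thus a combination of $Q_0$ and the $Q_{\alpha\beta}$. Since
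\[
\partial_\nu v\,\partial_\alpha\partial_\beta w-\partial_\alpha v\,\partial_\nu\partial_\beta w=Q_{\nu\alpha}(v,\partial_\beta w),
\]
we may symmetrize $g^{\alpha\beta\nu}$ in its three indices at the cost of null forms. The symmetrized expression is a combination of the terms $Q_0(v,\partial_\nu w)$ and $\partial_\nu v\,\Box w$. In the latter we insert the equation for $\Box w$. Hence $G$ is a combination of null forms plus a smooth function of $(\partial^\gamma u)_{|\gamma|\le2}$ which vanishes to third order. We conclude by the Leibniz and chain rules.
\end{proof}

In the next four statements, $u$ is a solution on $[0,T]$ for which
\[
\cB=\cB(T)=\sup_{0\le t\le T}\la t\ra^{-\delta}\|(u,\partial_tu)(t)\|_\cH+\big\||u|_2\big\|_{Z_T}
\]
is sufficiently small. All times, including those of vertices, lie in $[0,T]$, and no constant depends on $T$. We first trade a small power of $S$ for additional derivatives.

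\begin{lem}\label{lem:Higher}
For $t\in I_S$ and $\Sigma=\Sigma(z,S,R)$ we have
\[
\big\||u(t)|_7\big\|_{L^\infty}\lesssim\cB S^{-1+\delta},\qquad\big\||u(t)|_7\big\|_{L^2}\lesssim\cB S^\delta,\qquad\int_\Sigma|u|_7^2\lesssim\cB^2\rho^{\frac32}S^{-\frac{11}{10}+2\delta}.
\]
\end{lem}

\begin{proof}
Let $U=(u,\partial_tu)$. We first prove the estimates with $\nabla^jU$, $j\le7$, in place of $|u|_7$. The second one is then immediate. Put $\lambda=S^{\delta/7}$. The operator $\nabla^jP_{\le\lambda}$ is the convolution with a kernel of $L^1$-norm $O(S^\delta)$, and spatial translates of $\Sigma$ are cone pieces with the same parameters. Thus $\nabla^jP_{\le\lambda}U$ satisfies the first and the third estimate. Since $(N-9)\delta\ge7$, we also have
\[
\|\nabla^jP_{>\lambda}U(t)\|_{H^2}\lesssim\lambda^{9-N}\cB S^\delta\le\cB S^{-1+\delta}.
\]
By Sobolev's embedding and~\eqref{eq:Trace2}, this part satisfies them too.

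Finally, we solve~\eqref{eq:QW} for $\partial_t^2u$ and differentiate repeatedly. This expresses each $\partial^\gamma u$ with $|\gamma|\le7$ as a smooth function of the small quantities $(\nabla^jU)_{j\le7}$ which vanishes at the origin. Hence $|u|_7\lesssim\sum_{j\le7}|\nabla^jU|$.
\end{proof}

We split the Duhamel integral dyadically in time and set
\[
u_S^\gamma=\Box^{-1}(\chi_S\,\partial^\gamma G).
\]
Lemma~\ref{lem:Cone} gives the pointwise decay of these functions, with a gain in $S$.

\begin{prop}\label{prop:Pointwise}
Let $|\gamma|\le2$ and $z=(t_0,x_0)$. Then
\begin{equation}\label{eq:Point1}
|u_S^\gamma(z)|\lesssim\cB^2\la t_0\ra^{-1}S^{-\frac1{10}+5\delta}.
\end{equation}
If $t_0\ge8S$, we also have
\begin{equation}\label{eq:Point2}
|u_S^\gamma(z)|\lesssim S^{-\frac12+2\delta}\,\Box^{-1}\big(\mathbf 1_{I_S}|u|_7^2\big)(z).
\end{equation}
\end{prop}

\begin{proof}
By Kirchhoff's formula, $u_S^\gamma(z)=\sum_RA_R$ with
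\[
A_R=\frac1{4\pi}\int_{\Sigma(z,S,R)}\chi_S(s)\chi_R(r)\,r^{-1}\,\partial^\gamma G.
\]
We claim that
\begin{equation}\label{eq:AR}
|A_R|\lesssim R^{-1}\rho^{-\frac12}S^{2\delta}\int_{\Sigma(z,S,R)}|u|_7^2\qquad\text{for }R\ge2.
\end{equation}
For $S=1$ this follows from $|\partial^\gamma G|\lesssim|u|_7^2$. For $S\ge2$ we use Lemma~\ref{lem:Structure}. The cubic terms are $O(S^{-1+\delta}|u|_7^2)$, which suffices. The arguments of the null forms satisfy $\rho|\Box v|\lesssim\rho|u|_7^2\lesssim S^\delta|u|_7$, and therefore $\|v\|_\Sigma\lesssim S^\delta\||u|_7\|_{L^2(\Sigma)}$. Lemma~\ref{lem:Cone} with $\kappa=\chi_S(s)\chi_R(r)R/r$ now yields~\eqref{eq:AR}.

If $t_0\ge8S$, only $O(1)$ values of $R$ occur, and they satisfy $R\ge3S$. Hence $\rho=S$, and~\eqref{eq:AR} implies~\eqref{eq:Point2}.

In general at most $O(\log(2S))$ values of $R$ occur. For these we have $\rho/R=S/\max\{R,S\}\sim S/\la t_0\ra$. Estimate~\eqref{eq:AR} and Lemma~\ref{lem:Higher} thus give
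\[
|A_R|\lesssim\cB^2\frac\rho R\,S^{-\frac{11}{10}+4\delta}\lesssim\cB^2\la t_0\ra^{-1}S^{-\frac1{10}+4\delta}\qquad\text{for }R\ge2.
\]
If $A_1\ne0$, then $S\sim\la t_0\ra$, and $|A_1|\lesssim\cB^2S^{-2+2\delta}$ by the first estimate in Lemma~\ref{lem:Higher}. Summing over $R$, we obtain~\eqref{eq:Point1}.
\end{proof}

From Lemma~\ref{lem:Plane} we obtain the corresponding bounds in $L^2$.

\begin{prop}\label{prop:L2}
Let $|\gamma|\le2$. For all $t$ we have
\begin{align}
\sum_{\mu\in2^\Z}\mu^{\frac12}\|P_\mu u_S^\gamma(t)\|_{L^2}&\lesssim\cB^2S^{-\frac12+6\delta},\label{eq:Besov}\\
\|(u_S^\gamma,\partial_tu_S^\gamma)(t)\|_{H^1\times L^2}&\lesssim\cB^2S^{-\frac1{10}}.\label{eq:H1}
\end{align}
If $2S\le T$, then~\eqref{eq:H1} also holds, at all times, for the free wave which agrees with $u_S^\gamma$ for $t\ge2S$.
\end{prop}

\begin{proof}
Let $I=I_S\cap[0,t]$, and for the moment let $|\gamma|\le3$. Duhamel's formula gives
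\[
|\xi||\hat u_S^\gamma(t,\xi)|+|\partial_t\hat u_S^\gamma(t,\xi)|\le|J_+[\partial^\gamma G](\xi)|+|J_-[\partial^\gamma G](\xi)|.
\]
The same holds for the free wave, with $I=I_S$. By Lemma~\ref{lem:Higher}, the arguments of the null forms in Lemma~\ref{lem:Structure} satisfy $\|v\|_{I,\infty}\lesssim\cB S^{-1+2\delta}$ and $\|v\|_{I,2}\lesssim\cB S^{2\delta}$. The cubic terms are $O(\cB^3S^{-1+3\delta})$ in $L^1_IL^2_x$ and $O(\cB^3S^{3\delta})$ in $L^1_IL^1_x$. Lemma~\ref{lem:Plane} therefore implies
\[
\|J_\pm[\partial^\gamma G]\|_{L^2(|\xi|\le\mu)}\lesssim\cB^2S^{4\delta}\min\big\{S^{-1}(1+\mu S)^{\frac12+\delta},\ \mu^{\frac32}(1+\mu S)\big\}.
\]
Now let $|\gamma|\le2$ and $b_\mu=\|P_\mu u_S^\gamma(t)\|_{L^2}+\mu^{-1}\|P_\mu\partial_tu_S^\gamma(t)\|_{L^2}$. For $\mu\ge1$ we apply the last estimate with one additional spatial derivative. We obtain
\[
b_\mu\lesssim\cB^2S^{5\delta}\cdot
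\begin{cases}
\mu^{\frac12}&\text{if }\mu\le S^{-1},\\
\min\{\mu^{\frac32}S,(\mu S)^{-\frac12}\}&\text{if }S^{-1}\le\mu\le1,\\
\mu^{-\frac32+\delta}S^{-\frac12}&\text{if }\mu\ge1.
\end{cases}
\]
Hence $\sum_\mu\mu^{1/2}b_\mu\lesssim\cB^2S^{-1/2+5\delta}\log(2S)$, which gives~\eqref{eq:Besov}. The sum $\sum_\mu(1+\mu)b_\mu$ is dominated by the terms with $\mu\sim S^{-3/4}$ and is $O(\cB^2S^{-1/8+5\delta})$. Since $\frac18-5\delta=\frac1{10}$, this is~\eqref{eq:H1}.
\end{proof}

It remains to recover the bound on cones. Waves generated long before the time $S$ have spread out by then, and we estimate them with~\eqref{eq:Point2}. Waves generated more recently are small by~\eqref{eq:Besov}.

\begin{prop}\label{prop:ConeNL}
For $|\gamma|\le2$ and $\Sigma=\Sigma(z,S,R)$ we have
\[
\sum_{S'}\|u_{S'}^\gamma\|_{L^2(\Sigma)}\lesssim\cB^2\rho^{\frac34}S^{-\frac{11}{20}}.
\]
\end{prop}

\begin{proof}
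First let $16S'\le S^{7/8}$. On $\Sigma$ we then have $s\ge S/2\ge8S'$. Estimate~\eqref{eq:Point2}, Lemma~\ref{lem:Means} and Lemma~\ref{lem:Higher} yield
\[
\|u_{S'}^\gamma\|_{L^1(\Sigma)}\lesssim(S')^{-\frac12+2\delta}\rho^2S^{-1}\int_{I_{S'}}\big\||u|_7\big\|_{L^2}^2\dd s'\lesssim\cB^2\rho^2S^{-1}(S')^{\frac12+4\delta}.
\]
Multiplying by the $L^\infty$-bound~\eqref{eq:Point1} and using $\rho\le S$, we get
\[
\|u_{S'}^\gamma\|_{L^2(\Sigma)}^2\lesssim\cB^4\rho^{\frac32}S^{-\frac32}(S')^{\frac25+9\delta}.
\]
The square roots form a geometric series. Since $\frac78(\frac25+9\delta)<\frac25$, its sum satisfies the asserted bound.

Now let $16S'>S^{7/8}$. By~\eqref{eq:Trace2} and~\eqref{eq:Besov},
\begin{equation}\label{eq:Recent}
\|u_{S'}^\gamma\|_{L^2(\Sigma)}^2\lesssim\cB^4\rho\,(S')^{-1+12\delta}.
\end{equation}
If $R\le S$, then $\Sigma$ has measure $O(\rho^3)$, and~\eqref{eq:Point1} also bounds the left-hand side by $C\cB^4\rho^3S^{-2}$. The geometric mean of the two bounds, with weights $\frac34$ and $\frac14$, is
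\[
\|u_{S'}^\gamma\|_{L^2(\Sigma)}^2\lesssim\cB^4\rho^{\frac32}S^{-\frac12}(S')^{-\frac34+9\delta}.
\]
If $R>S$, then $\rho=S$, and the same estimate follows directly from~\eqref{eq:Recent}. We again sum a geometric series, and conclude since $\frac78(\frac34-9\delta)>\frac35$.
\end{proof}

We can now close the bootstrap argument.

\begin{thm}\label{thm:Det}
There is $\eps_0>0$ such that for $\|f\|_\cD\le\eps_0$ the solution of~\eqref{eq:QW} exists on $[0,\infty)$ and satisfies $\sup_T\cB(T)\lesssim\|f\|_\cD$. Moreover, there is a free wave $u_+$ with
\[
\|(u,\partial_tu)(t)-(u_+,\partial_tu_+)(t)\|_{H^1\times L^2}\lesssim\|f\|_\cD^2\la t\ra^{-\frac1{10}}\qquad\text{for }t\ge0.
\]
\end{thm}

\begin{proof}
Let $u$ be a solution on $[0,T]$ with $\cB=\cB(T)$ sufficiently small, and let $F=Wf$. For $|\gamma|\le2$ we have
\begin{equation}\label{eq:Rep}
\partial^\gamma u=\partial^\gamma F+F_\gamma+\sum_Su_S^\gamma,
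\end{equation}
where $F_\gamma$ is the free wave with the same Cauchy data as $\partial^\gamma(u-F)$. The function $u-F$ has vanishing data and solves $\Box(u-F)=G$. Thus $F_0=0$, and each datum of $F_\gamma$ is either zero or a derivative of $G$ of order at most one at $t=0$. Corollary~\ref{cor:L1} and Lemmas~\ref{lem:Structure} and~\ref{lem:Higher} show that
\[
\|F_\gamma\|_{Z_\infty}\lesssim\big\||u(0)|_7\big\|_{L^2}^2\lesssim\cB^2.
\]
Together with~\eqref{eq:Point1} and Proposition~\ref{prop:ConeNL}, we obtain $\||u|_2\|_{Z_T}\lesssim\|f\|_\cD+\cB^2$. Next, \eqref{eq:Rep} with $\gamma=0$ and~\eqref{eq:H1} give
\[
\|u(t)\|_{L^2}\lesssim\|f_0\|_{L^2}+\|f_1\|_{\dot H^{-1}}+\cB^2,
\]
while the energy inequality~\eqref{eq:Energy} yields
\[
\|\partial u(t)\|_{H^N}\lesssim\|f\|_\cH+\cB^2\int_0^t\la s\ra^{-1+\delta}\dd s\lesssim\|f\|_\cH+\cB^2\la t\ra^\delta.
\]
Altogether,
\[
\cB(T)\le C\|f\|_\cD+C\cB(T)^2
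\]
whenever $\cB(T)$ is sufficiently small.

We have $\cB(0)\lesssim\|f\|_\cH$, and $\cB$ is continuous in $T$. Indeed, on a compact time interval $|u|_2$ is bounded and uniformly continuous, and only finitely many pairs $(S,R)$ occur. For small $\eps_0$, a continuity argument and Lemma~\ref{lem:Local} now show that $u$ is global and that $\cB(T)\lesssim\|f\|_\cD$ for all $T$.

Finally, let $u_S^+$ be the free wave which agrees with $u_S^0$ for $t\ge2S$. By Proposition~\ref{prop:L2}, the series $u_+=F+\sum_Su_S^+$ converges in $H^1\times L^2$, and
\[
u(t)-u_+(t)=\sum_{2S>t}\big(u_S^0(t)-u_S^+(t)\big).
\]
The scattering estimate follows by summing~\eqref{eq:H1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We set
\[
\Lambda(\om)=\|(f_0^\om,f_1^\om)\|_\cD+\|(f_0^\om,-f_1^\om)\|_\cD.
\]
Corollary~\ref{cor:Prob}, applied to $(f_0,\pm f_1)$, gives~\eqref{eq:Moments}. If $\eps\Lambda(\om)\le\eps_0$, then Theorem~\ref{thm:Det} applies to the data $\eps f^\om$ and proves all assertions for $t\ge0$. The function $u(-t)$ has to solve a system which again satisfies~\eqref{eq:Taylor} and~\eqref{eq:Null}, with data $\eps(f_0^\om,-f_1^\om)$. After decreasing $\eps_0$ if necessary, a second application of Theorem~\ref{thm:Det} covers $t\le0$. Uniqueness follows from Lemma~\ref{lem:Local}.
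\end{proof}

\end{document}
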